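\documentclass[a4paper,UKenglish,cleveref,autoref]{lipics-v2021}
\hideLIPIcs
\nolinenumbers
\usepackage{mdframed}
\newtheorem{open_problem}{Open problem}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\vol}{\mathrm{vol}}

\title{On Computing Vertex Connectivity and $k$-Connected Components in Near-Linear Time}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\authorrunning{Claude}
\Copyright{Claude}

\begin{document}
\maketitle

\begin{abstract}
Hopcroft and Tarjan showed that a 2-connected graph can be split into its 3-connected components in linear time. In 1974, Aho, Hopcroft and Ullman asked whether the same can be done for higher connectivity. For unbounded connectivity, the best published bound for finding even one minimum vertex cut of a graph with $n$ vertices and $m$ edges is $m^{1+o(1)}$.

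In this paper, we give a randomised algorithm that runs in time $m\log^{O(1)}n$, whatever the connectivity $\kappa$ of the input graph. It computes $\kappa$, and it splits the graph along minimum vertex cuts until every part is $(\kappa+1)$-connected or has only $\kappa+1$ vertices. To our knowledge, not even an $m^{1+o(1)}$ bound was known for the second task. The algorithm is based on augmenting paths and calls no maximum flow routine. Its main ingredients are a graph search whose amortised cost depends on the vertices it visits rather than on their edges, and a method for completing the unfinished paths of one source with the paths of other sources.
\end{abstract}

\section{Introduction}

The \emph{vertex connectivity} $\kappa(G)$ of a graph $G$ is the least number of vertices whose deletion disconnects $G$. Two of the earliest applications of depth-first search concern this parameter. Tarjan \cite{Tarjan} split a connected graph into 2-connected components, and Hopcroft and Tarjan \cite{HT} split a 2-connected graph into 3-connected components, both in linear time. Aho, Hopcroft and Ullman \cite[Problem 5.30]{AHU} then asked for a linear-time algorithm that finds $k$-connected components for each $k$. Most later work has concentrated on the first step of this task, which is to find a single minimum vertex cut. In this paper, we carry out both this step and the full splitting, for arbitrary connectivity, in time that is linear up to logarithmic factors.

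\subsection{Literature Review}

Let $G$ have $n$ vertices, $m$ edges and connectivity $\kappa$. The notation $\Ot$ hides factors polylogarithmic in $n$.

For edge connectivity, a randomised $\Ot(m)$ algorithm has been known since the work of Karger \cite{Karger}. For vertex connectivity, Forster et al.\ \cite{Forster} gave a randomised algorithm with run-time $\Ot(m+n\kappa^3)$. Li et al.\ \cite{LNPSY} reduced the problem to maximum flow instances of total size $\Ot(m)$. With the flow algorithm of Chen et al.\ \cite{Chen}, this gives run-time $m^{1+o(1)}$, where the overhead exceeds every power of $\log n$. For deterministic algorithms, Jiang et al.\ \cite{JNSY} obtained $m^{1+o(1)}\kappa$.

\subsubsection{Bounded Connectivity}

Eppstein \cite{Eppstein} computed the vertex connectivity of planar graphs in linear time. Biedl and Murali \cite{BM} did so for 1-plane graphs without $\times$-crossings, and Biedl, Bose and Murali \cite{BBM} for further classes of drawn graphs. These algorithms use the drawing to confine a minimum cut to a region in which it is cheap to search. Korhonen \cite{Korhonen} dispensed with the drawing. He tests $k$-connectivity, and computes a so-called $k$-lean tree decomposition, in time $k^{O(k^2)}n+O(m)$. This answers the question in \cite{BM} about arbitrary 1-plane graphs, and leaves the dependence on $k$ as the remaining obstacle.

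The same obstacle appears in other work on the arrangement of minimum cuts. Grohe's decomposition \cite{Grohe} concerns cuts of size at most three, and the data structure of Pettie and Yin \cite{PY} for minimum cuts takes time $\Ot(m+\kappa^{O(1)}n)$ to build.

\subsection{Our Contribution}

Our first result removes both the dependence on $\kappa$ and the factor $m^{o(1)}$.

\begin{theorem}\label{thm:connectivity}
There is a randomised algorithm that runs in time $\Ot(m)$ and, with high probability, finds a minimum vertex cut of a given connected, non-complete graph.
\end{theorem}

Hopcroft and Tarjan split a graph at a cut $\{u,v\}$, give both parts a virtual edge $uv$, and continue as long as possible. The corresponding operation for larger cuts turns the cut into a clique in both parts. Repeating \cref{thm:connectivity} does not perform this efficiently, since there may be $\Omega(n)$ splits and each adds up to $\binom{\kappa}{2}$ edges. Our second result, stated in terms of tree decompositions (see \cref{sec:prelim}), performs all splits in near-linear total time.

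\begin{theorem}\label{thm:components}
There is a randomised algorithm that, given a connected, non-complete graph $G$ of connectivity $\kappa$, runs in time $\Ot(m)$ and with high probability returns a tree decomposition of $G$ in which
\begin{enumerate}
\item every adhesion set is a minimum vertex cut of $G$, and
\item every torso is $(\kappa+1)$-connected or is the complete graph $K_{\kappa+1}$.
\end{enumerate}
\end{theorem}

For $\kappa=1$ the torsos are the blocks of $G$. For $\kappa=2$ they are the triangles and 3-connected graphs among the split components of \cite{HT}. In this sense, \cref{thm:components} answers the question of Aho, Hopcroft and Ullman for every $\kappa$, up to randomisation and logarithmic factors. We have not tried to optimise the number of these factors. A near-linear maximum flow algorithm would give \cref{thm:connectivity} via \cite{LNPSY}, but we know of no earlier reduction that would give \cref{thm:components}.

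The proof has four steps. First, we show that $s$ augmentations of a bipartite matching take time $\Ot(m+ns)$, where only the explored part of the graph is counted. Li \cite{Li26}, extending Karger and Levine \cite{KL}, obtained $(m+ns)n^{o(1)}$ for directed flows of value $s$. We use his vertex potentials and logarithmic energy. The difference is that we do not balance all cuts. We adjust the potentials only on the cuts that the search meets, and this makes his minimum-ratio-cut data structure unnecessary.

Second, we compute \emph{isolating cuts} \cite{LP,AKT,LNPSY} for many terminals at once. As in \cite{Forster}, a search may stop at a random vertex, which keeps it short but leaves its path unfinished. The new observation is that most unfinished paths can be completed by running backwards along the paths of other terminals. Each such round halves the expected number of missing paths.

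Third, we find the smallest side of a minimum cut around each vertex of a random sample. Here we follow the case distinction of \cite{LNPSY}, and group vertices with similar neighbourhoods as in \cite{BJMY,JNSY}. We must do this without ever listing the virtual edges.

Fourth, we show that polylogarithmically many rounds of splitting off such sides produce the entire decomposition. The difficulty is that one split can destroy many others. We control this by treating the sides in order of size.

\subparagraph{Organisation of the Paper.} \Cref{sec:prelim} fixes notation, and \cref{sec:blocks} introduces the objects and elementary lemmas used throughout. The four steps above occupy \cref{sec:augment,sec:isolate,sec:connectivity,sec:split}. \Cref{sec:open} lists open questions.

\section{Preliminaries}\label{sec:prelim}

The input graph $G=(V,E)$ is simple, connected and not complete. Its minimum degree is $\delta$, so $\kappa\le\delta$ and $n\delta\le 2m$. Logarithms are to base 2. For a vertex set $X$, let $N(X)$ be the set of vertices outside $X$ that have a neighbour in $X$, and let $N[X]:=X\cup N(X)$. Two sets \emph{touch} if they intersect or are joined by an edge. The following standard inequalities hold in every graph, as one sees by counting the contribution of each vertex:
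\begin{align}
|N(X)|+|N(Y)|&\ge |N(X\cap Y)|+|N(X\cup Y)|,\label{eq:sub}\\
|N(X)|+|N(Y)|&\ge |N(X\setminus N[Y])|+|N(Y\setminus N[X])|.\label{eq:posi}
\end{align}

\subparagraph{Tree Decompositions.} A \emph{tree decomposition} assigns a \emph{bag} of vertices to each node of a tree, such that every edge lies in some bag and the bags containing any given vertex form a non-empty subtree. The intersection of two adjacent bags is an \emph{adhesion set}. The \emph{torso} of a node is the subgraph induced by its bag, with each incident adhesion set turned into a clique.

\subparagraph{Randomisation.} An event holds \emph{with high probability} (w.h.p.) if it fails with probability at most $n^{-c}$, for a constant $c$ of our choice. Here and in $\Ot$, the number $n$ always refers to $G$, even when a sub-routine works on a much smaller graph. The failure of such an event is called a \emph{fault}. Guarantees of sub-routines hold in the absence of faults, and expected run-times are measured up to termination or the first fault. To obtain the worst-case bounds in \cref{thm:connectivity,thm:components}, we restart the whole algorithm whenever it exceeds ten times its expected run-time, at most $O(\log n)$ times.

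\subparagraph{Expanders.} The \emph{volume} $\vol_J(X)$ of a vertex set $X$ in a graph $J$ is the sum of its degrees. The graph is a \emph{$\phi$-expander} if at least $\phi\min\{\vol_J(X),\vol_J(V(J)\setminus X)\}$ edges leave every set $X$. The only advanced tool that we need is the following data structure, which rests on the work of Saranurak and Wang \cite{SW}.

\begin{theorem}[Theorem 4.3 in \cite{Bernstein}]\label{thm:expander}
For some $\phi=1/\log^{O(1)}n$, one can maintain w.h.p.\ a partition of the edges of an initially empty graph into $\phi$-expanders, under $n^{O(1)}$ adaptively chosen insertions and deletions. An update, including the list of changes to the partition, takes $\Ot(1)$ amortised time. Each vertex belongs to $\Ot(1)$ of the expanders.
\end{theorem}

(The last property is stated in \cite{Bernstein} as a sum over all vertices. It holds for each vertex, because the partition consists of $\Ot(1)$ layers of vertex-disjoint expanders. Isolated vertices need not be stored.)

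\section{Building Blocks}\label{sec:blocks}

This section introduces pieces, which represent torsos compactly, and networks, in which we search for augmenting paths. It ends with two lemmas on sequences and sets.

\subsection{Pieces}

\begin{definition}[Piece]
A \emph{piece of order} $d\ge1$ is a graph $H$ whose vertices are partitioned into a non-empty \emph{interior} $A$ and a \emph{boundary} $B$, such that every interior vertex has at least $d$ neighbours. It is given by a list of \emph{explicit edges} and a list of \emph{cliques} with exactly $d$ vertices each. Two vertices are adjacent if they share an explicit edge or a clique. With $e$ explicit edges and $c$ cliques, its \emph{size} is $\|H\|:=e+d(|A|+c)+|B|$.
\end{definition}

Within a piece, ``clique'' always means a listed clique. All our pieces have size $n^{O(1)}$. Let $\kappa_H$ be the minimum of $|N(X)|$ over non-empty sets $X\subseteq A$, and call the minimisers \emph{tight}. By \eqref{eq:sub}, the union and the intersection of two intersecting tight sets are tight. Hence, if a vertex $x$ lies in a tight set, then it lies in a unique smallest one, which we denote by $M(x)$. To \emph{report} a set $X\subseteq A$ means to output $X$, $N(X)$, and the names of the cliques that meet $X$.

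\subsection{Networks}

\begin{definition}[Network]
A \emph{network} is an acyclic digraph with \emph{left}, \emph{middle} and \emph{right} nodes, where no arc enters a left node or leaves a right node. A left node \emph{sees} the right nodes that it can reach. A \emph{matching} is a set of disjoint pairs $(a,b)$ such that $a$ sees $b$. Left and right nodes in no pair are \emph{free}.
\end{definition}

Thus a network describes a bipartite graph, and the middle nodes only serve to shorten the description. Some right nodes that have a single incoming arc, from a node $z$, may be designated as \emph{outlets} of $z$.

The \emph{deficiency} of a set $Y$ of left nodes is $|Y|$ minus the number of right nodes seen from $Y$. We use the K\H{o}nig--Ore theorem in the following form (see \cite{LovaszPlummer}).

\begin{lemma}\label{lem:ore}
Given a maximum matching, the left nodes reachable by alternating paths from the free left nodes form the unique smallest set of maximum deficiency. This deficiency equals the number of free left nodes.
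\end{lemma}

\subsection{Trimming and Clustering}

The first lemma is a weak form of the prefix decomposition of Chuzhoy and Khanna \cite{CK}. Its proof is essentially the first phase of Irving's algorithm for stable roommates \cite{Irving}. Given a collection of sequences, call an element \emph{shared} if it occurs in at least two of them. Call a sequence \emph{engaged} if it has a shared element.

\begin{lemma}\label{lem:trim}
Given sequences, none of which repeats an element, one can in linear time replace each by a prefix such that the resulting collection has the following properties.
\begin{enumerate}
\item Every sequence that was shortened is engaged.
\item There is a permutation $\pi$ of the engaged sequences, without fixed points, such that the last element of $P$ is the first shared element of $\pi(P)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply the following rule as long as possible: if the first shared element $v$ of a sequence $P$ occurs in some $Q\neq P$ and is not last there, cut off the part of $Q$ after $v$. The sequence $P$ is only ever cut after a shared element, so it keeps $v$. Therefore $v$ remains shared until $Q$ is cut again, which proves (1).

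At the end, consider the sequences whose first shared element is $v$. If there is exactly one, map it to any other sequence containing $v$; that sequence ends at $v$. If there are several, then they all end at $v$, and we map them to one another cyclically. Images for different $v$ have different last elements. So this map is an injection of the set of engaged sequences into itself, and its inverse is the desired $\pi$.

For the run-time, keep in each sequence a pointer to its first shared element, and for each element a list of its occurrences. Pointers only move forwards, and each occurrence is deleted at most once. The list of $v$ must be scanned only the first two times that a pointer stops at $v$, since afterwards all sequences containing $v$ end there.
\end{proof}

The second lemma is a routine use of random projections.

\begin{lemma}\label{lem:cluster}
Let $\ell\ge1$. There is a number $D$ with $\ell\le D\in O(\ell\log^3n)$ such that any list of $n^{O(1)}$ sets of size $d$ can be partitioned into \emph{clusters}, in near-linear time, with the following guarantees.
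\begin{enumerate}
\item W.h.p., any two sets in the same cluster have symmetric difference of size at most $D$.
\item Any fixed sub-list whose union has at most $d+\ell$ elements lies in one cluster with probability at least $1/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Give each element $r\in\Theta(\log n)$ independent random signs, and map each set to the sum of the sign vectors of its elements. Two sets of the sub-list differ in at most $2\ell$ elements. By Hoeffding's inequality, w.h.p.\ any two of their images differ by at most $b\in\Theta(\sqrt{\ell\log n})$ in each coordinate. The clusters are the cells of a randomly shifted grid with side length $g:=4rb$. The grid splits the sub-list with probability at most $rb/g=1/4$, which gives (2). A sum of $s$ random signs takes any given value with probability at most $1/\sqrt s$. So two sets that differ in more than $D:=36g^2$ elements are within distance $g$ in a given coordinate with probability at most $1/2$. They share a cell with probability at most $2^{-r}$, which gives (1).
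\end{proof}

\section{Finding Augmenting Paths}\label{sec:augment}

A \emph{search} for an augmenting path grows a set $S$ of nodes. It first adds the free left nodes one at a time, and then repeatedly adds the head of an arc that leaves $S$. Whenever a node $z$ is added, the following happens at once.
\begin{itemize}
\item If $z$ is a free right node or has a free outlet, we augment the matching and end the search.
\item If $z$ is a matched right node, we add its partner to $S$.
\item Otherwise we \emph{open} $z$, that is, we read its outgoing arcs, unless an earlier search has already done so.
\end{itemize}
The usual implementation scans all arcs of $S$ in every search. We show that it is enough to pay for each arc once.

\begin{theorem}\label{thm:augment}
Suppose that we have access to a network with $n^{O(1)}$ nodes, a matching, and the list of free left nodes. One can perform a sequence of searches, each of which augments the matching or ends the sequence by correctly declaring the matching maximum, in expected time
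\[\Ot\big(\E[m_0+s(n_0+1)]\big).\]
Here $s$ is the number of searches, $n_0$ is the number of opened nodes, and $m_0$ is the number of arcs read.
\end{theorem}

\begin{proof}
We first give an outline. Say that an arc that has been read \emph{crosses} $S$ if it has exactly one end in $S$. Expanders let us sample crossing arcs, but a sampled arc is useless if it enters $S$. We therefore keep a potential $y(z)$ at each node, raise it slowly on $S$, and sample an arc less often when it climbs steeply. Useless samples are then paid for by the growth of an energy function, and useful samples pay for its decrease.

\subparagraph{The Algorithm.} Let $\nu\in n^{O(1)}$ exceed the number of nodes, and let $\varepsilon:=1/(c\log n)\le1/4$ for a large constant $c$. All potentials and a clock $\tau$ start at zero, and they are not reset between searches. The \emph{gap} of an arc $e=(u,v)$ is $g_e:=y(v)-y(u)$. To \emph{refresh} $e$ means to set its \emph{level} $\sigma_e$ to the largest power of two that is at most $\max\{1,g_e\}$. An arc is refreshed when it is read. For each level, we store the arcs of that level, without their directions, in a new copy of the data structure of \cref{thm:expander}.

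For an expander $J$ of level $\sigma_J$, let $X_J$ be whichever of $V(J)\cap S$ and $V(J)\setminus S$ has the smaller volume. Put $\rho:=\sum_J\vol_J(X_J)/\sigma_J$. Whenever the search needs an arc that leaves $S$, it repeats the following step.

\begin{mdframed}[skipabove=8pt,skipbelow=8pt,nobreak=true]
\centerline{One Step of a Search}
\begin{enumerate}
\item If $\rho=0$ or $\tau>\nu^3$, declare the matching maximum and stop.
\item Let $\eta$ be the power of two with $\varepsilon/2<\eta\rho\le\varepsilon$. Add $\eta$ to $\tau$, and to $y(z)$ for all $z\in S$.
\item Choose $J$ with probability $\vol_J(X_J)/(\sigma_J\rho)$. Choose a node of $X_J$ with probability proportional to its degree in $J$, and \emph{draw} a uniformly random arc $e$ of $J$ at this node.
\item If $e$ crosses $S$, refresh it. If moreover $e$ leaves $S$, add its head to $S$.
\end{enumerate}
\end{mdframed}

A crossing arc $e$ is drawn with probability exactly $p_e:=1/(\sigma_e\rho)$. In the step, its gap changes by $\eta\le\varepsilon\sigma_ep_e$, upwards if $e$ enters $S$ and downwards if $e$ leaves $S$. The gaps of all other arcs that have been read stay fixed. Let $p_{\rm in}$ and $p_{\rm out}$ be the sums of $p_e$ over the entering and the leaving arcs. By expansion,
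\begin{equation}\label{eq:phi}
p_{\rm in}+p_{\rm out}\ge\phi .
\end{equation}
In particular some arc $e$ crosses $S$, so $\eta\le\sigma_e/4\le\max\{1,\tau\}/4$. Hence $\tau$ and all potentials stay below $2\nu^3$. So there are $O(\log n)$ levels, and all numbers have $O(\log n)$ bits.

The \emph{drift} of an arc is the sum of the absolute changes of its gap since it was last refreshed. We count it as a fault if some arc $e$ has drift more than $\sigma_e/4$ at the end of a step. In every step up to and including the first fault, the drift is therefore at most $\sigma_e/2$, and so
\begin{equation}\label{eq:level}
\sigma_e/2\le\max\{1,g_e\}\le3\sigma_e .
\end{equation}

\subparagraph{Correctness.} If $\rho=0$, then no arc leaves $S$, and the matching is maximum. It remains to show that $\tau\le\nu^3$ as long as an augmenting path exists.

We claim that every gap is at least $-\nu$. Until an arc is read, its tail has potential zero, so its gap is non-negative. In each search, an arc $e$ leaves $S$ during at most one interval of steps, and it is not refreshed before the end of that interval. Its gap thus falls by at most $\sigma_e/2$. If $\sigma_e\ge2$, the gap stays positive, because it was at least $\sigma_e$ at the last refresh. If $\sigma_e=1$, it falls by at most $1/2$. There are at most $\nu$ searches, and the claim follows. Consequently, $y(a)-y(b)\le\nu^2$ whenever $a$ sees $b$.

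Let $\Lambda$ be the sum of the potentials of all left nodes minus that of all right nodes, and let $r$ be the current number of free left nodes. During each step, the left and right nodes in $S$ consist of all free left nodes and some matched pairs. The number of free left nodes never grows, so $\Lambda\ge r\tau$. If some matching leaves only $r-1$ left nodes free, then summing over its pairs gives $\Lambda\le(r-1)\tau+\nu^3$. Hence $\tau\le\nu^3$.

\subparagraph{Number of Steps.} Let $\psi(g):=g$ for $g\le1$ and $\psi(g):=1+\ln g$ for $g\ge1$, so that $\psi'(g)=1/\max\{1,g\}$. Define the energy $\Phi:=\sum_e\psi(g_e)$, where the sum is over the arcs read so far. It starts at zero, does not decrease when an arc is read, and is always at most $O(m_0\log n)$. By \eqref{eq:level} and \eqref{eq:phi}, one step changes $\Phi$ by at least
\[
\eta\rho\Big(\frac{p_{\rm in}}{3}-2p_{\rm out}\Big)\ \ge\ \varepsilon\Big(\frac{p_{\rm in}}{6}-2p_{\rm out}\Big)\ \ge\ \varepsilon\Big(\frac{\phi}{6}-3p_{\rm out}\Big).
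\]
Summing over all steps shows that their number is $\Ot(m_0+\sum p_{\rm out})$. The expectation of $\sum p_{\rm out}$ is the expected number of steps that add a node to $S$. In each search $|S|\in O(n_0+1)$, because every matched right node comes with its partner. So the expected number of steps is within the stated bound.

\subparagraph{Faults.} For an arc $e$ to gain drift more than $\sigma_e/4$, the probabilities $p_e$ of the steps in which it crosses $S$ must sum to more than $1/(4\varepsilon)$, without $e$ being drawn in any of them. Since $1-p\le\exp(-p)$, this happens after any given refresh with probability at most $\exp(-1/(4\varepsilon))$. The expected number of refreshes up to the first fault is $n^{O(1)}$. For large $c$, there is thus w.h.p.\ no fault.

\subparagraph{Implementation.} We raise potentials implicitly, by recording the value of $\tau$ at which each node joined $S$. For each expander, we keep its nodes inside and outside $S$ in two search trees weighted by degree. A further tree holds the expanders, weighted by $\vol_J(X_J)/\sigma_J$. A node lies in $\Ot(1)$ expanders, so adding it to $S$, and removing it when the search ends, takes $\Ot(1)$ time. Drawing, reading and refreshing an arc take $\Ot(1)$ amortised time.
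\end{proof}

\section{Isolating Many Vertices at Once}\label{sec:isolate}

Let $H$ be a piece of order $d$, and let $T\subseteq A$ be an independent set of \emph{terminals}. A set $X$ \emph{isolates} $t\in T$ if $t\in X\subseteq A\setminus N[T\setminus\{t\}]$. Let $\lambda_t$ be the least value of $|N(X)|$ over such sets. By \eqref{eq:sub}, there is a unique smallest set $X_t$ that attains it. For $t\ne t'$, the sets $X_t\setminus N[X_{t'}]$ and $X_{t'}\setminus N[X_t]$ still isolate $t$ and $t'$. By \eqref{eq:posi} and minimality, $X_t$ and $X_{t'}$ therefore do not touch.

\begin{theorem}\label{thm:isolate}
In expected time $\Ot(\|H\|)$, one can report $X_t$ for every $t\in T$ with $\lambda_t\le d$.
\end{theorem}

\subsection{Fans as Matchings}

Let $Z_t:=B\cup N(T\setminus\{t\})$. A \emph{fan} of $t$ is a set of vertex-disjoint paths in $H-T$, each from $N(t)$ to $Z_t$. A path may be a single vertex. By passing to subpaths, we may assume that only the first vertex of each path is in $N(t)$, and only the last is in $Z_t$.

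Define a network $\calN_t$ as follows. It has a left copy of each vertex outside $T$, a right copy of each vertex outside $T\cup N(t)$, and a middle node for each clique. It has the following arcs, whenever both ends exist.
\begin{itemize}
\item The left copy of any vertex has an arc to its own right copy.
\item The left copy of $v\in Z_t$ has one further arc, to an outlet $v^*$.
\item The left copy of $v\notin Z_t$ has arcs to the right copies of its explicit neighbours and to the cliques that contain $v$.
\item A clique has arcs to the right copies of its vertices.
\end{itemize}

A fan gives a matching. For a path $v_1\dots v_j$, match the left copy of each $v_i$ to the right copy of $v_{i+1}$, and that of $v_j$ to $v_j^*$. Match every vertex outside $N(t)$ and outside the fan to itself. Conversely, take any matching whose free left nodes all lie in $N(t)$. Start at a matched vertex of $N(t)$ and repeatedly move to the vertex to which the current one is matched, until an outlet is reached. The resulting paths are disjoint, because the vertices of $N(t)$ have no right copies. So they form a fan. In both directions, the number of free left nodes is $|N(t)|$ minus the number of paths.

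If an alternating path from a free left node reaches the left copy of $v\in Z_t$, then $v^*$ is free, since $v^*$ can be reached only from $v$. Hence no vertex of $Z_t$ is ever opened, and the set in \cref{lem:ore} avoids $Z_t$. A set $Y$ of left nodes avoids $Z_t$ exactly when $Y\cup\{t\}$ isolates $t$, and then its deficiency is $|N(t)|-|N(Y\cup\{t\})|$. By \cref{lem:ore}, a largest fan of $t$ has $\lambda_t$ paths, and an ordinary alternating search from its matching finds $X_t$.

We never build $\calN_t$. Each clique contains at most one terminal, so all sets $N(t)$, and the number of terminals adjacent to each vertex, can be computed in time $O(\|H\|)$. After that, arcs are generated when they are read. The pairs that match a vertex to itself are not stored.

\subsection{Completing the Fans}

\begin{proof}[Proof of \cref{thm:isolate}]
Let $k:=d+1$. For each terminal $t$, we maintain a \emph{target} $k_t$ with $\min\{k,\lambda_t\}\le k_t\le k$, and a fan with $k_t-\Delta_t$ paths, where $\Delta_t\ge0$. Initially $k_t=k$ and the fans are empty. We work in phases until $\Delta:=\sum_t\Delta_t$ is zero. At that point $k_t=\min\{k,\lambda_t\}$ for all $t$, and we report $X_t$ by an ordinary search whenever $k_t\le d$. Since the sets $X_t$ do not touch, each clique meets at most one of them, and these searches take total time $\Ot(\|H\|)$.

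Give an interior vertex $z$ the \emph{weight} $w(z)$ equal to $k$ plus the number of explicit edges and cliques at $z$. Give each clique the weight $k+d$. The total weight $W$ satisfies $\Delta\le W\in O(\|H\|)$. A phase has three parts.

\smallskip\noindent\textbf{Part (a): Choose slots.} Let $\theta:=\Delta/(2W)$. An interior vertex or clique $z$ is \emph{heavy} if $\theta w(z)\ge1$, and then it receives $\lfloor\theta w(z)\rfloor$ \emph{slots}. Otherwise it is \emph{light}, and it receives one slot with probability $\theta w(z)$, independently of all others. The expected number of slots is at most $\Delta/2$. All terminals use the same slots.

\smallskip\noindent\textbf{Part (b): Augment.} Treat each terminal $t$ with $\Delta_t>0$ separately. Extend $\calN_t$ by making the slots of each clique, and of each non-terminal vertex outside $Z_t$, into outlets. Starting from the fan of $t$, apply \cref{thm:augment} for at most $\Delta_t$ searches. The resulting matching describes disjoint \emph{routes}. A route is a path from $N(t)$ that either ends in $Z_t$, or is followed by a slot of its last vertex or of a clique containing that vertex. We regard this slot as the last element of the route. If the matching is declared maximum, then $\lambda_t$ is at most the number of routes, and we lower $k_t$ to this number. Now every terminal $t$ has exactly $k_t$ routes. (If $\Delta_t=0$, these are the paths of its fan.)

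\smallskip\noindent\textbf{Part (c): Splice.} Apply \cref{lem:trim} to the routes of all terminals together. A route that is not engaged is unchanged. We discard it if it ends in a slot, and keep it otherwise. The \emph{stem} of an engaged route is its part strictly before the first shared element. We replace each engaged route $P$ by $P$ followed by the reversed stem of $\pi(P)$.

\smallskip
We verify that this gives a fan for each $t$. Let $P$ be an engaged route of $t$. The routes of $t$ are disjoint, so $\pi(P)$ belongs to a terminal $t'\neq t$. The new sequence therefore ends in $N(t')\subseteq Z_t$. It contains a slot only if the last element of $P$ is a slot. This cannot be the slot of a vertex, since that vertex would be an earlier shared element of $\pi(P)$. If it is the slot of a clique, then the elements before and after it lie in that clique, and we simply delete the slot. Finally, the stems that are appended to routes of $t$ come from distinct routes of other terminals and contain no shared elements. So they avoid one another and all routes of $t$, and the new sequences are disjoint paths.

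The discarded routes end in distinct slots. Hence the new value of $\Delta$ is at most the number of slots, and its expectation is at most half the old value. W.h.p.\ there are $O(\log n)$ phases.

It remains to bound the time for one phase. Consider Part (b) for a terminal $t$. A heavy node $z$ is opened only after $\lfloor\theta w(z)\rfloor\ge\theta w(z)/2$ searches have ended in its slots. Now let $z$ be light. Until a search of $t$ first reaches $z$, the computation for $t$ is independent of whether $z$ has a slot. So this search ends at $z$ with probability $\theta w(z)$. There are at most $\Delta_t$ searches, and so the opened nodes have expected total weight at most $2\Delta_t/\theta$. Each node $z$ has $O(w(z))$ outgoing arcs, and $w(z)\ge k\ge\Delta_t$. By \cref{thm:augment}, the expected time for $t$ is $\Ot(\Delta_t/\theta)$. The sum over all terminals is $\Ot(\Delta/\theta)=\Ot(W)$.

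All other work in the phase is near-linear in $\|H\|$ plus the total length of the routes. In Part (b), this length grows by at most the number of opened nodes plus $O(\Delta)$. In Part (c), it grows by at most $|A|+|B|$, because the stems are disjoint. Its expectation thus stays in $\Ot(\|H\|)$ over $O(\log n)$ phases.
\end{proof}

\section{Computing Vertex Connectivity in Near-Linear Time}\label{sec:connectivity}

We now show how to find $M(x)$ for all vertices $x$ of a random sample, provided that $|M(x)|$ is at most the inverse of the sampling rate. Both main theorems follow from this.

\begin{theorem}\label{thm:sample}
Let $H$ be a piece of order $d$, let $1\le q\le|A|$, and put $\ell:=|A|/q$. Let $x_1,\dots,x_q$ be independent uniformly random vertices of $A$. In expected time $\Ot(\|H\|)$, one can report for each $x_j$ a list of subsets of $A$ that contain $x_j$. If $\kappa_H\le d$, then w.h.p.\ this list includes $M(x_j)$ whenever $M(x_j)$ exists and has at most $\ell$ vertices.
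\end{theorem}

Let $D$ be as in \cref{lem:cluster}. Call the interior vertices and the cliques \emph{objects}. We assign to each object $z$ a set $\Gamma(z)$ of $d$ vertices. For a clique, this is its vertex set. For a vertex, it is a clique containing the vertex if there is one, and a set of $d$ explicit neighbours otherwise. If $\ell>d$, put $U:=A$. If $\ell\le d$, let $U$ consist of those interior vertices that belong to $\Gamma(v)$ for at most $2d$ vertices $v\in A$.

For the analysis, assume that $\kappa_H\le d$, and fix a sampled vertex $x$ such that $L:=M(x)$ exists and has at most $\ell$ vertices. Then $|N[L]|\le d+\ell$. Also $x\in U$, because $x\in\Gamma(v)$ implies $v\in N[x]\subseteq N[L]$. We call $L$ \emph{sparse} if $|N[L]\cap U|\le4D$, and \emph{dense} otherwise. If $\ell>d$, then $L$ is always sparse. The algorithm runs one procedure for each case.

\subsection{Sparse Sides}

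If $L$ is sparse, then the expected number of other samples in $N[L]\cap U$ is at most $4D/\ell$. W.h.p.\ their number is at most some $\beta\in O(\log^3n)$.

Repeat the following $O(\beta\log n)$ times. Mark each sampled vertex of $U$ with probability $1/(2\beta)$, let $T$ be a maximal independent set of marked vertices, and apply \cref{thm:isolate}. With probability at least $1/(4\beta)$, the vertex $x$ is the only marked vertex of $N[L]$. In that case $x\in T$ and $L$ isolates $x$. Since $L$ is the smallest tight set containing $x$, we get $X_x=L$, and $L$ is reported. The total expected time is $\Ot(\|H\|)$.

\subsection{Dense Sides}

This procedure is run only if $\ell\le d$, and it is repeated $O(\log n)$ times. Cluster the objects by applying \cref{lem:cluster} to the sets $\Gamma(z)$. If $z$ is a vertex of $L$ or a clique that meets $L$, then $\Gamma(z)\subseteq N[L]$. So with probability at least $1/2$, all these objects lie in one cluster. Suppose that they do.

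\begin{claim}\label{claim:small}
If $L$ is dense, then its cluster contains at most $4d$ vertices.
\end{claim}

\begin{proof}
Let the cluster contain $c$ vertices, and put $s:=|N[L]\cap U|>4D$. The set $\Gamma(x)$ misses at most $\ell$ vertices of $N[L]$. Hence $\Gamma(v)$ misses at most $\ell+D\le2D$ of them, for each vertex $v$ of the cluster. Count the pairs $(v,u)$ with $v$ a vertex of the cluster and $u\in\Gamma(v)\cap N[L]\cap U$. By the definition of $U$, we get $cs/2\le c(s-2D)\le2ds$.
\end{proof}

We process every cluster $C$ that has at most $4d$ vertices; it may contain many more cliques. Let $K:=\Gamma(z)$ for some object $z\in C$. For a clique $z$, put $E(z):=\Gamma(z)$. For a vertex $z$, let $E(z)$ consist of $z$ and its explicit neighbours. Let $A_C$ be the set of vertices $v\in C$ such that $|E(v)\setminus K|\le2D$ and all cliques containing $v$ belong to $C$. For the cluster of $L$ we have $L\subseteq A_C$, since $|N[L]\setminus K|\le2D$. All sets $A_C$ and $E(z)\setminus K$, and the symmetric differences $\Gamma(z)\mathbin\triangle K$, can be computed in total time $\Ot(\|H\|)$.

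\begin{claim}\label{claim:network}
Let $K'$ be a vertex set, given by the difference $K'\mathbin\triangle K$ of size at most $2D$. In time $\Ot(|C|D)$, one can build a network $\calN(K')$ with left nodes $A_C$ and $O(|C|)$ middle nodes, in which each $v\in A_C$ sees exactly $N[v]\setminus K'$.
\end{claim}

\begin{proof}
Make each clique of $C$ a middle node. Give each such clique, and each vertex of $A_C$, arcs to its set $E(z)\setminus K'$. This set lies in $(E(z)\setminus K)\cup(K\setminus K')$, so it is found with $O(D)$ membership tests.

It remains to let each vertex reach the cliques that contain it. Order $A_C$ so that the vertices of $K$ come first. Build a balanced binary tree with leaves $A_C$ in this order, direct its arcs towards the root, and make its inner nodes middle nodes. A clique of $C$ differs from $K$ in at most $D$ vertices, so it meets $A_C$ in $O(D)$ intervals. These are the leaves of $O(D\log n)$ subtrees. Add an arc from the root of each such subtree to the clique.
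\end{proof}

First compute a maximum matching of $\calN(K)$. This needs at most $4d+1$ searches, so by \cref{thm:augment} it takes expected time $\Ot(|C|(D+d))=\Ot(|C|d)$. Then do the following for each sampled vertex $x'\in A_C$.
\begin{enumerate}
\item Find $N[x']\setminus\Gamma(x')$ by traversing $\calN(\Gamma(x'))$ from $x'$. If this set has more than $\ell$ vertices, skip $x'$; this does not happen for $x'=x$. Otherwise $|N[x']\mathbin\triangle K|\le2D$.
\item Build $\calN(N[x'])$. Take the maximum matching of $\calN(K)$ and remove the pairs whose right node lies in $N[x']$. This loses at most $|N[x']\setminus K|$ pairs, while the size of a maximum matching grows by at most $|K\setminus N[x']|$. Hence at most $2D+1$ searches produce a maximum matching.
\item Report the set $Y$ of \cref{lem:ore}. The search that finds $Y$ also finds $N[Y]\setminus N[x']$ and the cliques that meet $Y$.
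\end{enumerate}
The vertex $x'$ sees nothing in $\calN(N[x'])$, so it belongs to every set of maximum deficiency. A set $Y\ni x'$ has deficiency $|N[x']|-|N(Y)|$. Thus we report the smallest minimiser of $|N(Y)|$ subject to $x'\in Y\subseteq A_C$. For $x'=x$, this is $L$.

Each sampled vertex costs expected time $\Ot(|C|D+d)$. The clustering is independent of the sample, so $C$ contains at most $4d/\ell$ samples in expectation. As $D\in\Ot(\ell)$, the total expected time is $\Ot(qd+\sum_C|C|d)\subseteq\Ot(\|H\|)$. This completes the proof of \cref{thm:sample}.

\subsection{Finding a Minimum Cut}

\begin{proof}[Proof of \cref{thm:connectivity}]
For a vertex $r$ with $N[r]\neq V$, let $H_r$ be the piece of order $\delta$ with interior $V\setminus N[r]$ and boundary $N(r)$. Its explicit edges are the edges of $G$ at interior vertices, and it has no cliques. Choose $\Theta(n\log n/(n-\delta))$ random vertices $r$. For each one with $N[r]\ne V$, and each power of two $q\le|V\setminus N[r]|$, apply \cref{thm:sample} to $H_r$ a total of $\Theta(\log n)$ times. Return the smallest neighbourhood of a reported set. Every such neighbourhood is a vertex cut, since it separates the set from $r$.

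Let a minimum vertex cut separate the remaining vertices into non-empty sets $L$ and $R$ with $|L|\le|R|$. Then $|R|\ge(n-\delta)/2$, so w.h.p.\ some chosen $r$ lies in $R$. The interior $A$ of this piece contains $L$, and hence $\kappa_{H_r}=\kappa\le\delta$. Let $L'$ be a smallest tight set of $H_r$, so that $M(x)=L'$ for all $x\in L'$. For one value of $q$ we have $|L'|\le|A|/q<2|L'|$. Each sample of this size meets $L'$ with probability at least $1-\exp(-1/2)$. So w.h.p.\ $L'$ is reported.

The interior of $H_r$ has fewer than $n-\delta$ vertices. Therefore $H_r$ has size $O(\min\{m,n(n-\delta)\})$ and can be built in that time. The sizes sum to $O(m\log n)$ if $\delta\le n/2$, and to $O(n^2\log n)\subseteq O(m\log n)$ otherwise.
\end{proof}

\section{Splitting into \texorpdfstring{$(\kappa+1)$}{(k+1)}-Connected Components}\label{sec:split}

We now prove \cref{thm:components}. We describe a partial decomposition by a nested family of vertex sets, and enlarge this family in rounds. Each round applies \cref{thm:sample} once to every torso.

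\subsection{Families of Fragments}

Compute a minimum vertex cut $S_0$ by \cref{thm:connectivity}. Every non-empty subset $X$ of a component of $G-S_0$ has $|N(X)|\ge\kappa$, since $N(X)$ separates $X$ from the other components. Call $X$ a \emph{fragment} if $G[X]$ is connected and $|N(X)|=\kappa$. The components of $G-S_0$ are fragments. By \eqref{eq:sub}, two intersecting fragments have a union that is a fragment and an intersection with exactly $\kappa$ neighbours. Two fragments are \emph{compatible} if one contains the other or they do not touch.

We maintain a family $\calF$ of pairwise compatible fragments, which initially consists of the components of $G-S_0$. The \emph{children} of $Y\in\calF$ are the maximal members properly contained in $Y$. Let $A_Y$ be the set of vertices of $Y$ that lie in no child. Since $Y$ is connected, $A_Y$ is non-empty and adjacent to every child. The sets $A_Y$ partition $V\setminus S_0$, so $|\calF|\le n$.

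Define a piece $H_Y$ with interior $A_Y$ and boundary $N(Y)$. Its explicit edges are the edges of $G$ from $A_Y$ to $A_Y\cup N(Y)$, and it has a clique $N(X)$ for each child $X$. The \emph{lift} of a set $Z\subseteq A_Y$ is the union of $Z$ and all children adjacent to $Z$. The neighbourhood of the lift in $G$ equals the neighbourhood of $Z$ in $H_Y$. Hence $H_Y$ is a piece of order $\kappa$, we have $\kappa_{H_Y}=\kappa$, and $A_Y$ is tight. For each $Y$ we store $A_Y$, $N(Y)$, $|Y|$ and the list of children. From this, all pieces can be built in time $O(m+n\kappa)=O(m)$, which also bounds their total size.

For $u\in A_Y$, write $A(u):=A_Y$, let $M(u)$ be taken in $H_Y$, and let $F(u)$ be the lift of $M(u)$.

\begin{lemma}\label{lem:smallest}
The set $F(u)$ is a fragment compatible with all of $\calF$, and it is contained in every such fragment that contains $u$.
\end{lemma}

\begin{proof}
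By minimality, $M(u)$ is connected in $H_Y$, so its lift is a fragment. The lift lies in $Y$ and contains every child that it touches, so it is compatible with $\calF$. Now let $X\ni u$ be a fragment compatible with $\calF$. If $X\supseteq Y$, we are done. Otherwise $X\subseteq Y$, and $X$ contains every child that it touches. Then $X$ contains the lift of $Z:=X\cap A_Y$, and every neighbour of that lift lies in $N(X)$. So $Z$ is tight, and $M(u)\subseteq Z$.
\end{proof}

In particular, $F(u)$ can only grow when $\calF$ grows. Call $u$ \emph{settled} if $F(u)\in\calF$, or equivalently, if $M(u)=A(u)$. By \cref{lem:smallest}, a settled vertex stays settled.

\begin{lemma}\label{lem:done}
If all vertices of $V\setminus S_0$ are settled, then the bags $A_Y\cup N(Y)$ form a tree decomposition as in \cref{thm:components}.
\end{lemma}

\begin{proof}
Join each member to its children, and join one component of $G-S_0$ to all the others. Every edge with an end outside $S_0$ lies in the bag of a smallest member that contains one of its ends, and $S_0$ lies in the bag of each component. If $X$ is a child of $Y$, then $N(X)$ lies in the bag of $Y$, so the bags containing a vertex form a subtree. The adhesion sets are the minimum cuts $N(Y)$, and the torso of $Y$ is $H_Y$ with $N(Y)$ turned into a clique.

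Suppose that deleting at most $\kappa$ vertices disconnects this torso. Then some component $Z$ avoids $N(Y)$, and $Z$ is tight. As its vertices are settled, $Z=A_Y$. But then all of $N(Y)$ was deleted and there is no other component, a contradiction. The torso has at least $\kappa+1$ vertices, so the lemma follows.
\end{proof}

\subsection{Final Algorithm}

We proceed in \emph{stages} $\omega=1,2,4,\dots,2^{\lceil\log n\rceil}$. In stage $\omega$, a vertex $u$ is \emph{active} if it is not settled and $|F(u)|\le\omega$. The stage consists of $\Theta(\log^5n)$ rounds, after which w.h.p.\ no vertex is active, as we show below. By induction, every unsettled vertex has $|F(u)|>\omega/2$ throughout stage $\omega$. After the last stage, all vertices are settled.

A round treats each piece as follows. Here $A$ is the interior of the piece, and $M_0$ and $F_0$ denote the values of $M$ and $F$ at the start of the round.

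\begin{mdframed}[skipabove=8pt,skipbelow=8pt,nobreak=true]
\centerline{One Round in a Piece}
\begin{enumerate}
\item Pick a uniformly random power of two $q\le|A|$, and put $\ell:=|A|/q$. Let $Z$ denote the set of active vertices $u\in A$ with $\ell/2<|M_0(u)|\le\ell$.
\item Sample $x_1,\dots,x_q$ and apply \cref{thm:sample}.
\item For $j=1,\dots,q$, if $x_j\in Z$, consider the maximal sets among those \emph{chosen} so far in this round. If $F_0(x_j)$ touches one of them without intersecting it, do nothing. Otherwise, choose the union of $F_0(x_j)$ and those maximal sets that it intersects.
\item Add all chosen sets to $\calF$.
\end{enumerate}
\end{mdframed}

Every chosen set is a fragment with more than $\omega/2$ vertices. It is the lift of a subset of $A$, so it is compatible with the old family. By construction, it is compatible with the sets chosen before it.

A round takes expected time $\Ot(m)$ over all pieces. Indeed, we do not compute $Z$. For each $x_j$, we take the smallest reported set with $\kappa$ neighbours. It exists and has at most $\ell$ vertices exactly when $|M_0(x_j)|\le\ell$, and then it equals $M_0(x_j)$. Its list of cliques gives $|F_0(x_j)|$, so we can decide whether $x_j\in Z$. We keep the maximal chosen sets in a union-find structure on the interior vertices and the children. The set $F_0(x_j)$ intersects a chosen set if and only if they share an interior vertex or a child. It touches the chosen set if and only if the latter contains a vertex of $N[M_0(x_j)]$, taken in the piece. Both tests take time near-linear in the size of the report. The neighbourhood of a new set is found from the neighbourhoods of the merged sets, in time $\Ot(\kappa)$ for each of them.

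\subsection{Number of Rounds}

Although $F(u)$ may grow, the next lemma shows that $M(u)$ only shrinks while $u$ is active. This is the reason for working in stages.

\begin{lemma}\label{lem:shrink}
Let $u\in A$ be active before and after a round. Then every chosen set that touches $F_0(u)$ intersects it, and after the round $M(u)\subseteq M_0(u)$.
\end{lemma}

\begin{proof}
Suppose that a chosen set $X$ touches $F_0(u)$ but is disjoint from it. The new set $F(u)$ contains $F_0(u)$ and is compatible with $X$, so it contains $X$. Then $|F(u)|\ge|F_0(u)|+|X|>\omega$, and $u$ is no longer active.

Let $Y$ be the smallest member of the new family that contains $u$. Let $F'$ be the union of $F_0(u)\cap Y$ and all children of $Y$ that intersect $F_0(u)$. By repeated use of \eqref{eq:sub}, we have $|N(F')|=\kappa$. Put $M':=M_0(u)\cap A_Y=F'\cap A_Y$. Any child of $Y$ that is adjacent to $M'$ touches $F_0(u)$, and therefore intersects it. (For a chosen set we have just shown this, and for an old member it follows from compatibility.) So $F'$ contains the lift of $M'$, and every neighbour of that lift lies in $N(F')$. Hence $M'$ is tight in $H_Y$, and $M(u)\subseteq M'$.
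\end{proof}

Define $\Psi(u):=1+\log|A(u)|+\log|M(u)|$ if $u$ is active, and $\Psi(u):=0$ otherwise. No vertex becomes active during a stage. By \cref{lem:shrink}, $\Psi(u)$ therefore never increases during a stage. We say that $u$ \emph{advances} in a round if $\Psi(u)$ drops by at least 1.

\begin{lemma}\label{lem:advance}
If a piece has $a$ active vertices, then the expected number of them that advance in one round is $\Omega(a/\log^3n)$.
\end{lemma}

\begin{proof}
We analyse the round as if all reports were correct. The sets $Z$ for the different values of $q$ partition the active vertices of the piece. With probability at least $1/(1+\log n)$, we pick a value with $|Z|\ge a/(1+\log n)$. Fix this value, and let $R$ be the number of vertices that advance. Note that if $x\in Z$, then every vertex $v\in M_0(x)$ is active, since $M_0(v)\subseteq M_0(x)$.

\smallskip\noindent\textbf{Case (a): $q=1$.} Each $x\in Z$ has $|M_0(x)|>|A|/2$, so $|A|<2a$. With probability at least $|Z|/(2|A|)$, we have $x_1\in Z$ and at least half of the vertices $u\in Z$ satisfy $|M_0(u)|\ge|M_0(x_1)|$. Each such $u$ advances. For if $u\in M_0(x_1)$, then $M_0(u)=M_0(x_1)$ and $u$ becomes settled. Otherwise the new set $A(u)$ lies in $A\setminus M_0(x_1)$, which has fewer than $|A|/2$ vertices. Thus $\E[R]\ge|Z|^2/(8a)$.

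\smallskip\noindent\textbf{Case (b): $q\ge2$.} Call a vertex of $A$ \emph{covered} once it lies in a chosen set. Suppose that $v$ is first covered when $x_j$ is treated. Then $v$ was active, and after the round $A(v)\subseteq M_0(x_j)$. As $\ell\le|A|/2$, every covered vertex advances.

Call $u\in Z$ \emph{fresh} at a given moment if Step 3 would choose a set for $u$ and at least half of $M_0(u)$ is not covered. A vertex $u\in Z$ that fails to be fresh at some moment advances. Indeed, if Step 3 would do nothing for $u$, then $u$ becomes inactive by \cref{lem:shrink}. Suppose instead that more than half of $M_0(u)$ is covered. If $u$ ends the round active and not covered, then its new set $M(u)$ consists of vertices of $M_0(u)$ that are not covered, again by \cref{lem:shrink}. So $|M(u)|$ has been halved.

It follows that at least $|Z|-R$ vertices are fresh at every moment. The vertex $x_j$ is uniform in $A$ and independent of the earlier samples. If it is fresh, then at least $\ell/4$ further vertices become covered. Therefore
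\[
\E[R]\ \ge\ q\cdot\frac{|Z|-\E[R]}{|A|}\cdot\frac{\ell}{4}\ =\ \frac{|Z|-\E[R]}{4},
\]
which gives $\E[R]\ge|Z|/5$.
\end{proof}

Since $\Psi(u)\le1+2\log n$, \cref{lem:advance} shows that each round multiplies the expectation of $\sum_u\Psi(u)$ by at most $1-\Omega(1/\log^4n)$. An active vertex contributes at least 1 to this sum. So after $\Theta(\log^5n)$ rounds, w.h.p.\ no vertex is active. There are $O(\log n)$ stages, and each round takes expected time $\Ot(m)$. Together with \cref{lem:done}, this proves \cref{thm:components}.

\section{Open Problems for Future Work}\label{sec:open}

Randomness enters our algorithms in several places. The hardest use to remove appears to be the sampling of a vertex from the small side of a minimum cut. The algorithm also gives no certificate that the cut it returns is minimum.

\begin{open_problem}
Can vertex connectivity be computed in time $m^{1+o(1)}$ by a deterministic algorithm, or by a randomised algorithm that never errs?
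\end{open_problem}

Like the algorithm of Hopcroft and Tarjan, \cref{thm:components} raises the connectivity by one. To iterate it, one would need to handle cliques that are smaller than the cuts being sought. Our treatment of dense sides relies on the two sizes being equal.

\begin{open_problem}
Given a graph and an integer $k$, can one repeatedly split along minimum cuts, until every torso is $k$-connected or complete, in total time $\Ot(m+nk)$?
\end{open_problem}

\begin{thebibliography}{99}
\bibitem{AKT} A.~Abboud, R.~Krauthgamer and O.~Trabelsi. Subcubic algorithms for Gomory--Hu tree in unweighted graphs. STOC 2021.
\bibitem{AHU} A.~V.~Aho, J.~E.~Hopcroft and J.~D.~Ullman. \emph{The Design and Analysis of Computer Algorithms}. Addison-Wesley, 1974.
\bibitem{Bernstein} A.~Bernstein, J.~van den Brand, M.~Probst Gutenberg, D.~Nanongkai, T.~Saranurak, A.~Sidford and H.~Sun. Fully-dynamic graph sparsifiers against an adaptive adversary. ICALP 2022. arXiv:2004.08432.
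\bibitem{BBM} T.~Biedl, P.~Bose and K.~Murali. Computing vertex and edge connectivity of graphs embedded with crossings. arXiv:2407.00586.
\bibitem{BM} T.~Biedl and K.~Murali. On computing vertex connectivity of 1-plane graphs. ICALP 2023. arXiv:2212.06782.
\bibitem{BJMY} J.~Blikstad, Y.~Jiang, S.~Mukhopadhyay and S.~Yingchareonthawornchai. Global vs.\ $s$-$t$ vertex connectivity beyond sequential: almost-perfect reductions and near-optimal separations. STOC 2025.
\bibitem{Chen} L.~Chen, R.~Kyng, Y.~P.~Liu, R.~Peng, M.~Probst Gutenberg and S.~Sachdeva. Maximum flow and minimum-cost flow in almost-linear time. FOCS 2022.
\bibitem{CK} J.~Chuzhoy and S.~Khanna. Algorithms for single-source vertex connectivity. FOCS 2008.
\bibitem{Eppstein} D.~Eppstein. Subgraph isomorphism in planar graphs and related problems. \emph{J.~Graph Algorithms Appl.}, 3(3), 1999.
\bibitem{Forster} S.~Forster, D.~Nanongkai, T.~Saranurak, L.~Yang and S.~Yingchareonthawornchai. Computing and testing small connectivity in near-linear time and queries via fast local cut algorithms. SODA 2020.
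\bibitem{Grohe} M.~Grohe. Quasi-4-connected components. ICALP 2016.
\bibitem{HT} J.~E.~Hopcroft and R.~E.~Tarjan. Dividing a graph into triconnected components. \emph{SIAM J.~Comput.}, 2(3), 1973.
\bibitem{Irving} R.~W.~Irving. An efficient algorithm for the ``stable roommates'' problem. \emph{J.~Algorithms}, 6(4), 1985.
\bibitem{JNSY} Y.~Jiang, C.~Nalam, T.~Saranurak and S.~Yingchareonthawornchai. Deterministic vertex connectivity via common-neighborhood clustering and pseudorandomness. STOC 2025.
\bibitem{Karger} D.~R.~Karger. Minimum cuts in near-linear time. \emph{J.~ACM}, 47(1), 2000.
\bibitem{KL} D.~R.~Karger and M.~S.~Levine. Fast augmenting paths by random sampling from residual graphs. \emph{SIAM J.~Comput.}, 44(2), 2015.
\bibitem{Korhonen} T.~Korhonen. Linear-time algorithms for $k$-edge-connected components, $k$-lean tree decompositions, and more. STOC 2025. arXiv:2411.02658.
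\bibitem{Li26} J.~Li. Balancing weights, directed sparsification, and augmenting paths. arXiv:2604.14633, 2026.
\bibitem{LNPSY} J.~Li, D.~Nanongkai, D.~Panigrahi, T.~Saranurak and S.~Yingchareonthawornchai. Vertex connectivity in poly-logarithmic max-flows. STOC 2021.
\bibitem{LP} J.~Li and D.~Panigrahi. Deterministic min-cut in poly-logarithmic max-flows. FOCS 2020.
\bibitem{LovaszPlummer} L.~Lov\'asz and M.~D.~Plummer. \emph{Matching Theory}. North-Holland, 1986.
\bibitem{PY} S.~Pettie and L.~Yin. The structure of minimum vertex cuts. ICALP 2021.
\bibitem{SW} T.~Saranurak and D.~Wang. Expander decomposition and pruning: faster, stronger, and simpler. SODA 2019.
\bibitem{Tarjan} R.~E.~Tarjan. Depth-first search and linear graph algorithms. \emph{SIAM J.~Comput.}, 1(2), 1972.
\end{thebibliography}

\end{document}
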